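\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\begin{document}
\title{Connectivity Equals Minimum Degree in Geodetic Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is \emph{geodetic} if every two vertices are joined by exactly one shortest path. Etgar and Linial showed that a $2$-connected geodetic graph of minimum degree at least $3$ is $3$-connected. We prove the optimal form of their theorem: the connectivity of every $2$-connected geodetic graph equals its minimum degree. The same method bounds the diameter of such a graph in terms of its longest isometric cycle. Together with a theorem of Elder, Gardam, Piggott, Spriano and Townsend, this shows that a finitely generated group with a geodetic Cayley graph is plain, which answers a question of Shapiro. We also construct $2$-connected geodetic graphs whose minimum degree and diameter are both arbitrarily large.
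\end{abstract}

\section{Introduction}
Graphs in this paper are simple and undirected, and they are finite unless we say otherwise. We write $d(u,v)$ for the distance between two vertices, $\delta(G)$ for the minimum degree and $\kappa(G)$ for the vertex connectivity. If $W$ is a walk, then $W(u,v)$ is its part from $u$ to $v$, and $*$ stands for concatenation. A \emph{geodesic} is a shortest path. A graph is \emph{geodetic} if every two vertices $u,v$ are joined by a unique geodesic, which we call $\pi(u,v)$.

The problem of describing all geodetic graphs goes back to Ore \cite{Ore} and remains open. Stemple and Watkins \cite{SW} reduced it to the case of \emph{geodetic blocks}, by which we mean $2$-connected geodetic graphs on at least three vertices, and they settled the planar case. Etgar and Linial \cite{EL} proved that a geodetic block with $\delta(G)\ge 3$ is $3$-connected. As far as we know, this is the strongest general bound on the connectivity to date. It does not improve as the degrees grow, whereas the only evident obstruction to high connectivity is the inequality $\kappa(G)\le\delta(G)$.

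\begin{problem}\label{prob:conn}
Does a large minimum degree force a geodetic block to be highly connected?
\end{problem}

Little is known about the diameter either. Bridgland \cite{Bridgland} found geodetic blocks of diameter $4$ with large minimum degree, and block designs yield examples of diameter $5$ \cite{SOA,EL}. According to Stober and Wei\ss{} \cite{StW}, who listed all geodetic blocks on at most $25$ vertices, no family of larger diameter without vertices of degree $2$ was known. The following question was posed in \cite{EL}.

\begin{problem}\label{prob:diam}
Is the diameter of geodetic blocks with $\delta(G)\ge 3$ unbounded?
\end{problem}

Upper bounds on the diameter matter in group theory. A group is \emph{plain} if it is a free product of finitely many finite groups and a free group of finite rank. Plain groups have geodetic Cayley graphs, and Shapiro \cite{Shapiro} asked whether any other finitely generated group has one. Elder, Gardam, Piggott, Spriano and Townsend \cite{EGPST} proved that such a group is virtually free. They did so by bounding the length of the \emph{isometric} cycles, those that contain the geodesic between any two of their vertices. Earlier, Elder and Piggott \cite{EP} had shown that a geodetic block whose isometric cycles have length at most $5$ has diameter at most $2$. We know of no such bound for longer cycles.

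We answer both problems in the affirmative and supply the missing bound. Our main theorem is the following.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Every geodetic block $G$ satisfies $\kappa(G)=\delta(G)$. Moreover, if $G$ is not a cycle, then suppressing its vertices of degree $2$ yields a simple graph $H$ with $\kappa(H)=\delta(H)\ge 3$.
\end{restatable}

The proof in \cite{EL} studies the distances to the two vertices of a cut. Ours works with isometric cycles instead, and its lemmas also give the next result.

\begin{restatable}{theorem}{diamthm}\label{thm:diam}
Let $G$ be a finite or infinite geodetic block in which every isometric cycle has length at most $2R+1$. Then the diameter of $G$ is at most $1+\binom{R}{2}$.
\end{restatable}

For $R=2$ this is the theorem of Elder and Piggott. In Corollary~\ref{cor:plain} we deduce the answer to Shapiro's question. Without a restriction on the cycles there is no bound on the diameter, however large the degrees are.

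\begin{restatable}{theorem}{constrthm}\label{thm:constr}
For every prime power $q\ge 3$ and every integer $w\ge 1$ there is a geodetic block of minimum degree $q$ and diameter $4w+1$.
\end{restatable}

\section{Isometric Cycles and Connectivity}\label{sec:conn}
This section is devoted to Theorem~\ref{thm:main}. Throughout it $G$ is geodetic, and none of the lemmas requires $G$ to be finite.

An isometric cycle has odd length $2r+1$, since antipodal vertices of an even one would be joined by two geodesics. We call $r$ its \emph{radius}. The geodesics that lie on the cycle are exactly its paths of length at most $r$. A vertex and an edge of the cycle are \emph{opposite} if the vertex is at distance $r$ from both ends of the edge. The intersection of two distinct isometric cycles contains the geodesic between any two of its vertices, so it is either empty or a geodesic.

The first lemma is known, see \cite{EP} and the references given for \cite[Lemma 3.1]{EGPST}. We include its short proof.

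\begin{lemma}\label{lem:cycle}
Let $ab$ be an edge and let $v\notin\{a,b\}$. If $\pi(v,a)$ and $\pi(v,b)$ begin with different edges, then they have the same length, and together with $ab$ they form an isometric cycle.
\end{lemma}
\begin{proof}
If the lengths were different, one geodesic would extend the other. So both have length $r$, say. By uniqueness they meet only at $v$, and we get a cycle $v_0=v,v_1,\ldots,v_{2r}$, with indices modulo $2r+1$. Call $v_i$ \emph{good} if both paths of length $r$ that leave $v_i$ along the cycle are geodesics. Thus $v_0$ is good. If $v_i$ is good, then its neighbor $v_{i-1}$ is not on $\pi(v_i,v_{i+r})$, so $d(v_{i+r},v_{i-1})\ge r$. Since $v_{i-1}=v_{i+2r}$, the vertex $v_{i+r}$ is good. As $r$ is coprime to $2r+1$, all vertices are good.
\end{proof}

A walk is \emph{reduced} if it never traverses an edge and immediately returns along it.

\begin{lemma}\label{lem:overlap}
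Let $W=(w_0,\ldots,w_k)$ be a reduced walk, and let $i\le j$ be such that $(w_0,\ldots,w_j)$ and $(w_i,\ldots,w_k)$ are geodesics. If $W$ is not a geodesic, then $i>0$, $j<k$, and some isometric cycle contains the path $(w_{i-1},\ldots,w_{j+1})$.
\end{lemma}
\begin{proof}
Let $W'=(w_s,\ldots,w_t)$ be a minimal subwalk that is not a geodesic. Then $s<i$ and $t>j$. The geodesic $\pi(w_s,w_{t-1})$ begins with the edge $w_sw_{s+1}$. We have $w_s\ne w_t$, for otherwise the geodesic $(w_{s+1},\ldots,w_t)$ would be a single edge and $W$ would not be reduced. If $\pi(w_s,w_t)$ also began with $w_sw_{s+1}$, it would equal $W'$. So Lemma~\ref{lem:cycle} applies to $w_s$ and the edge $w_{t-1}w_t$, and gives an isometric cycle containing $W'$.
\end{proof}

\begin{lemma}\label{lem:shared}
Let $uh$ be a common edge of isometric cycles $C$ and $C'$, and let $x\in C$ and $y\in C'$ be the vertices opposite to it. Then $\pi(x,u)*\pi(u,y)$ is not a geodesic.
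\end{lemma}
\begin{proof}
The walk $\pi(x,h)*\pi(h,y)$ has the same length, and is at $h$ when the given walk is at $u$.
\end{proof}

For an edge $pz$, the \emph{branch} $B(p,z)$ is the set of vertices $v$ for which $\pi(p,v)$ begins with $pz$. Every branch induces a connected subgraph, and the $\deg(p)$ branches at $p$ partition $V(G)\setminus\{p\}$. Gorovoy and Zmiaikou \cite{GZ} obtained the transitivity step in the next proof in the special case where the geodesics from $p$ form a subdivided star.

\begin{proposition}\label{prop:link}
In a geodetic block, any two edges with a common vertex lie on an isometric cycle.
\end{proposition}
\begin{proof}
Fix a vertex $p$. Call two distinct neighbors $z,z'$ of $p$ \emph{linked} if the path $(z,p,z')$ lies on an isometric cycle. By Lemma~\ref{lem:cycle}, this is the case whenever an edge joins $B(p,z)$ to $B(p,z')$. Since $G-p$ is connected, the linked pairs form a connected graph on the neighbors of $p$. To see that this graph is complete, it suffices to show that distinct $z,z'$ are linked whenever both are linked to some $h$.

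Take isometric cycles $C$ through $(z,p,h)$ and $C'$ through $(z',p,h)$. Let $x\in C$ and $y\in C'$ be opposite to $ph$. The walk $\pi(x,p)*\pi(p,y)$ passes through $(z,p,z')$, so it is reduced. By Lemma~\ref{lem:shared} it is not a geodesic. Lemma~\ref{lem:overlap} now gives an isometric cycle through $(z,p,z')$.
\end{proof}

In particular the branches at $p$ are pairwise adjacent, so a geodetic block with a vertex of degree $\Delta$ has a $K_{\Delta+1}$ minor. To compare branches at different vertices we need a way to make new isometric cycles. The next lemma completes two overlapping ones to a subdivision of $K_4$ whose four triangles are all isometric.

\begin{lemma}\label{lem:join}
Let $C,C'$ be isometric cycles of radii $r,r'$ whose intersection is a path $Q=\pi(p,q)$ of length $\rho\ge 1$. Let $x\in C$ be the vertex for which $\pi(x,q)$ has length $r$ and ends with $Q$. Let $y\in C'$ be the vertex for which $\pi(p,y)$ has length $r'$ and begins with $Q$. Suppose that $\pi(x,p)*Q*\pi(q,y)$ is a geodesic. Then there are vertices $m\in C\setminus Q$ and $m'\in C'\setminus Q$ with the following properties.
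\begin{enumerate}
\item $C=Q*\pi(q,m)*\pi(m,p)$ and $C'=Q*\pi(q,m')*\pi(m',p)$.
\item For $u\in\{p,q\}$, the closed walk $F_u=\pi(u,m)*\pi(m,m')*\pi(m',u)$ is an isometric cycle.
\item $F_q$ contains $\pi(q,y)$, and its radius is at least $r+1-\rho+d(q,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $xx'$ be the edge of $C$ opposite to $q$, and let $yy'$ be the edge of $C'$ opposite to $p$. Neither $x'$ nor $y'$ is on $Q$. Put $k=d(x,y)=r+r'-\rho$. The neighbor $x'$ of $x$ is not on $\pi(x,y)$, which is contained in $\pi(x,q)\cup C'$. Hence $d(x',y)\ge k$, and since the walk $\pi(x',q)*\pi(q,y)$ has length $k$, it equals $\pi(x',y)$. By symmetry, $\pi(x,y')=\pi(x,p)*\pi(p,y')$ has length $k$.

We claim that $d(x',y')=k$. This distance is at least $k$, because $y'$ is not on $\pi(x',y)$, which is contained in $C\cup\pi(p,y)$. If it were $k+1$, then $(x',x)*\pi(x,y')$ and $\pi(x',y)*(y,y')$ would be two geodesics with different first edges. The claim follows.

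Let $m$ be the last common vertex of $\pi(x',y)$ and $\pi(x',y')$. We have
\[
d(x',q)+d(q,y')=r+(r'-\rho+1)=k+1,
\]
so $q$ is not on $\pi(x',y')$. Therefore $m$ lies on $\pi(x',q)$ and $m\ne q$, whence $m\in C\setminus Q$. By Lemma~\ref{lem:cycle},
\[
F_q=\pi(m,q)*\pi(q,y)*(y,y')*\pi(y',m)
\]
is an isometric cycle of radius $d(m,q)+d(q,y)$. Symmetrically, the last common vertex $m'$ of $\pi(y',x)$ and $\pi(y',x')$ lies on $\pi(y',p)$ and differs from $p$, and
\[
F_p=\pi(m',p)*\pi(p,x)*(x,x')*\pi(x',m')
\]
is an isometric cycle.

The initial segment $\pi(x',m)$ of $\pi(x',y')$ lies in $C\setminus Q$, and the final segment $\pi(m',y')$ lies in $C'\setminus Q$. They are disjoint, so $m$ precedes $m'$ on $\pi(x',y')$. Thus $F_p$ consists of the arc of $C$ from $p$ to $m$ through the edge $xx'$, followed by $\pi(m,m')$ and $\pi(m',p)$. The geodesic $\pi(p,m)$ lies on both $C$ and $F_p$. If it were the arc of $C$ through $q$, then $F_p$ would contain $C$ and hence equal it, although $m'\notin C$. So $\pi(p,m)$ is the arc through $xx'$. In the same way, $\pi(q,m')$ is the arc of $C'$ through $yy'$. This proves items 1 and 2. Finally, $d(p,m)\le r$ and $\rho+d(q,m)+d(m,p)=2r+1$, so $d(q,m)\ge r+1-\rho$. This proves item 3.
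\end{proof}

Two sets of vertices \emph{touch} if they intersect or are joined by an edge. A \emph{thread} is a path of positive length whose inner vertices all have degree $2$ in $G$. In particular, every edge is a thread. A cycle that contains one edge of a thread contains all of it.

\begin{lemma}\label{lem:touch}
Let $p,q$ be the ends of a thread $Q$ in a geodetic block. Then every branch at $p$ touches every branch at $q$.
\end{lemma}
\begin{proof}
Let $X=B(p,z)$ and $Y=B(q,w)$. Suppose first that $pz$ and $qw$ lie on a common isometric cycle, of radius $r$. Each of $X,Y$ contains $r$ consecutive vertices of this cycle. Two such arcs touch, as the cycle has only $2r+1$ vertices.

So assume that no isometric cycle contains both $pz$ and $qw$. By Proposition~\ref{prop:link} there are isometric cycles $C$ through $Q$ and $pz$, and $C'$ through $Q$ and $qw$. Since $qw$ is not on $C$ and $pz$ is not on $C'$, neither edge is on $Q$, and $C\cap C'=Q$. Let $\rho$ be the length of $Q$, and define $x,y$ as in Lemma~\ref{lem:join}. The walk $\pi(x,p)*Q*\pi(q,y)$ is a geodesic, since otherwise Lemma~\ref{lem:overlap} would give an isometric cycle through $(z,p)*Q*(q,w)$. So Lemma~\ref{lem:join} applies. Note that $\pi(p,m)$ begins with $pz$ and that $\pi(q,m')$ begins with $qw$.

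Write $\pi(m,m')=(v_0,\ldots,v_s)$. The geodesics $\pi(p,m)$ and $\pi(p,m')$ leave $p$ in different directions along $F_p$, so the edge of $F_p$ opposite to $p$ is $v_av_{a+1}$ for some $a$. Likewise the edge of $F_q$ opposite to $q$ is $v_bv_{b+1}$ for some $b$. Then
\[
v_0,\ldots,v_a\in X\qquad\text{and}\qquad v_{b+1},\ldots,v_s\in Y .
\]
If $a\ge b$, then the edge $v_bv_{b+1}$ joins $X$ to $Y$, and we are done.

It remains to rule out $a<b$. Let $\varphi(v)=d(v,p)-d(v,q)$, so that $|\varphi|\le\rho$ everywhere. In the step from $v_j$ to $v_{j+1}$, the distance to $p$ rises if $j<a$, stays the same if $j=a$, and falls if $j>a$. The distance to $q$ behaves in the same way with $b$ in place of $a$. So if $a<b$, the vertex $v=v_{a+1}$ satisfies
\[
-\rho\le\varphi(v_{b+1})<\varphi(v)=\varphi(m)-1<\rho .
\]
The length $d(m,p)+d(m,q)+\rho$ of $C$ is odd, so $\varphi(v)\equiv\rho\pmod 2$. Therefore $t=(\rho-\varphi(v))/2$ is an integer with $0<t<\rho$. Let $u$ be the inner vertex of $Q$ at distance $t$ from $p$. The cycle $F_p$ uses no edge of $Q$ at $p$, so $v$ is not an inner vertex of $Q$. Every path from $v$ to $u$ must then pass through $p$ or $q$. But
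\[
d(v,p)+t=d(v,q)+\rho-t,
\]
so there are two geodesics from $v$ to $u$ with different last edges, a contradiction.
\end{proof}

All the ingredients of the main theorem are now in place.
\mainthm*
\begin{proof}
If $\delta(G)=2$, then $\kappa(G)=2$ because $G$ is $2$-connected. If $\delta(G)\ge 3$, then $H=G$. So it suffices to prove the second assertion.

The vertices of $H$ are the vertices of $G$ of degree at least $3$, and its edges are the threads between them. A loop of $H$ would give a cut vertex of $G$. If $Q$ is a thread with an end of degree at least $3$, then Proposition~\ref{prop:link} gives two distinct isometric cycles through $Q$, so $Q$ is a geodesic (as was shown in \cite{SW}). Hence $H$ has no parallel edges. It is therefore simple, and has more than $\delta(H)$ vertices.

Let $S\subset V(H)$ with $|S|<\delta(H)$. We show that $H-S$ is connected. Every $p\in V(H)$, whether in $S$ or not, has more than $|S|$ branches in $G$, and these are pairwise disjoint. Choose one, $X_p$, that avoids $S$. Being connected, it lies in a single component $K_p$ of $G-S$. If $p$ and $q$ are adjacent in $H$, then $X_p$ and $X_q$ touch by Lemma~\ref{lem:touch}, so $K_p=K_q$. Since $H$ is connected, all the $K_p$ are one component $K$. A vertex $p\in V(H)\setminus S$ has a neighbor in $X_p$, and so belongs to $K$. Thus any two vertices of $H-S$ are joined in $G-S$, and hence in $H-S$.

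We conclude that $\kappa(H)\ge\delta(H)$. The reverse inequality holds in every graph.
\end{proof}

\section{Isometric Cycles and Diameter}\label{sec:diam}
The idea behind Theorem~\ref{thm:diam} is to cover a geodesic greedily by overlapping isometric cycles, and to apply Lemma~\ref{lem:join} at every overlap. The radius of the $i$-th cycle produced in this way exceeds the length of the $i$-th step by at least $i$.

\diamthm*
\begin{proof}
Let $P=(u_0,\ldots,u_k)$ be a geodesic with $k\ge 2$. Put $b_0=1$. As long as $b_i<k$, let $b_{i+1}$ be the largest $j\le k$ such that $P(u_{b_i-1},u_j)$ lies on an isometric cycle. By Proposition~\ref{prop:link} we have $b_{i+1}>b_i$, so the process ends with $b_t=k$ for some $t$. We claim that for $i=1,\ldots,t$ there are an isometric cycle $F_i$ and a neighbor $h_i\ne u_{b_{i-1}+1}$ of $u_{b_{i-1}}$ such that:
\begin{enumerate}
\item[(a)] $F_i$ contains the path $(h_i,u_{b_{i-1}},\ldots,u_{b_i})$;
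\item[(b)] the radius of $F_i$ is at least $b_i-b_{i-1}+i$;
\item[(c)] if $i<t$, then no isometric cycle contains the path $(h_i,u_{b_{i-1}},\ldots,u_{b_i+1})$.
\end{enumerate}
The theorem follows from the claim. Indeed, (b) gives $1\le b_i-b_{i-1}\le R-i$, so $t\le R-1$ and
\[
k=1+\sum_{i=1}^t(b_i-b_{i-1})\le 1+\sum_{i=1}^{R-1}(R-i)=1+\binom R2 .
\]

For $i=1$ take $h_1=u_0$, and let $F_1$ be an isometric cycle through $P(u_0,u_{b_1})$. Its radius is at least $b_1$, and (c) holds by the choice of $b_1$. Now let $i<t$ and suppose that $F_i$ and $h_i$ are given. Write $r$ for the radius of $F_i$, and put $q=u_{b_i}$ and $q'=u_{b_{i+1}}$. Let $h$ be the neighbor of $q$ on $F_i$ other than $u_{b_i-1}$, and let $x\in F_i$ be opposite to the edge $qh$. By (a) and (b), the geodesic $\pi(x,q)$ ends with $(h_i,u_{b_{i-1}},\ldots,q)$. By (c) and Lemma~\ref{lem:overlap}, the walk
\[
W=\pi(x,q)*P(q,u_k)
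\]
is a geodesic. Condition (c) also shows that $u_{b_i+1}\notin F_i$, and in particular $h\ne u_{b_i+1}$.

\paragraph{The next cycle.}
Let $p$ be the first vertex of $W$ such that $W(p,q')$ lies on an isometric cycle, and let $C'$ be such a cycle. The vertex $p$ precedes $q$ by the definition of $b_{i+1}$, and it does not precede $u_{b_{i-1}}$ by (c). So $Q=W(p,q)$ has length $\rho$ with $1\le\rho\le b_i-b_{i-1}$. The predecessor $p^-$ of $p$ on $W$ lies on $F_i$, but not on $C'$ by the choice of $p$. The successor $u_{b_i+1}$ of $q$ lies on $C'$ but not on $F_i$. Hence $F_i\cap C'=Q$.

Define $y\in C'$ as in Lemma~\ref{lem:join}. As $W(p,q')$ is a geodesic on $C'$, it is an initial segment of $\pi(p,y)$. Consider the walk $W(x,p)*\pi(p,y)$. Its parts from $x$ to $q'$ and from $p$ to $y$ are geodesics, and no isometric cycle contains $W(p^-,q')$. By Lemma~\ref{lem:overlap} the whole walk is a geodesic.

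So Lemma~\ref{lem:join} applies to $F_i$ and $C'$. Let $F_{i+1}$ be the cycle $F_q$ that it provides, and put $h_{i+1}=h$. This cycle contains the edge $hq$ by items 1 and 2 of that lemma, and it contains $\pi(q,y)$ by item 3. This gives (a). Since $r-\rho\ge i$, its radius is at least
\[
r+1-\rho+d(q,y)\ge (i+1)+(b_{i+1}-b_i),
\]
which gives (b).

\paragraph{Condition (c).}
Suppose that $i+1<t$, and put $q''=u_{b_{i+1}+1}$. Assume that an isometric cycle $C''$ contains $(h,q)*P(q,q'')$, and let $y''\in C''$ be opposite to $qh$. Then $\pi(q,y'')$ begins with $P(q,q'')$. The cycles $F_i$ and $C''$ share the edge $qh$, so by Lemma~\ref{lem:shared} the reduced walk $\pi(x,q)*\pi(q,y'')$ is not a geodesic. Its part from $x$ to $q''$ is a subpath of $W$, and its part from $q$ to $y''$ is a geodesic too. By Lemma~\ref{lem:overlap}, some isometric cycle contains $P(u_{b_i-1},q'')$. This contradicts the choice of $b_{i+1}$, and the claim is proved.
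\end{proof}

A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits of vertices. We use the following result.

\begin{theorem}[{\cite[Propositions 5.4 and 5.5]{EGPST}}]\label{thm:egpst}
In a locally finite, quasi-transitive geodetic graph, the isometric cycles have bounded length.
\end{theorem}

The passage from finite blocks to plain groups below is the one used by Elder and Piggott \cite{EP}.

\begin{corollary}\label{cor:plain}
All blocks of a locally finite, quasi-transitive geodetic graph are finite. Consequently, a group that has a geodetic Cayley graph with respect to some finite generating set is plain.
\end{corollary}
\begin{proof}
A path with both ends in a block stays in that block. So each block other than a single edge is a geodetic block, and its isometric cycles are isometric in the whole graph. By Theorems~\ref{thm:egpst} and~\ref{thm:diam} it has finite diameter. Being locally finite, it is finite.

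Now let $\Gamma$ be a group with a locally finite geodetic Cayley graph $G$. Consider the tree whose nodes are the vertices and the blocks of $G$, in which each block is joined to its vertices. The group $\Gamma$ acts on this tree without inversions. It acts freely on $V(G)$, so the edges of the tree have trivial stabilizers and the nodes have finite stabilizers. The quotient graph is finite, because $\Gamma$ is transitive on $V(G)$ and each vertex lies in finitely many blocks. By Bass--Serre theory \cite{Serre}, $\Gamma$ is a free product of finitely many finite groups and a free group of finite rank.
\end{proof}

By \cite[Theorem C]{EGPST}, a finitely generated group has a geodetic Cayley graph if and only if it is presented by a finite, inverse-closed, confluent, length-reducing rewriting system. So the corollary also proves the inverse-closed case of the conjecture of Madlener and Otto \cite{MO} that groups with finite confluent length-reducing presentations are plain.

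\section{Geodetic blocks of arbitrarily large diameter}\label{sec:constr}
The graphs of diameter $5$ in \cite{SOA,EL} come from designs. In the version of \cite{EL}, each line of an affine plane is replaced by a clique, which is matched to the points of the line. We observe that the resulting graph can itself play the role of the clique, so that the construction can be iterated. Related operations on geodetic graphs were studied by Parthasarathy and Srinivasan \cite{PS} and by Plesn\'\i k \cite{Plesnik}. Our proof does not depend on them.

Let $\ell$ be odd. An \emph{$\ell$-frame} is a geodetic block with a set of distinguished vertices, called \emph{terminals}, such that:
\begin{enumerate}
\item any two distinct terminals are at distance $\ell$;
\item every vertex $x$ has a unique nearest terminal $t(x)$, and $d(x,t)-d(x,t(x))$ is odd for every other terminal $t$.
\end{enumerate}
We call $\eta(x)=d(x,t(x))$ the \emph{height} of $x$. By the triangle inequality, the differences in the second condition are at most $\ell$.

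Let $H$ be an $\ell$-frame with $N\ge 3$ terminals, where $N$ is a prime power. An affine plane of order $N$ has $N^2$ points, with $N$ points on each line and $N+1$ lines through each point. For each line $L$ take a separate copy $H_L$ of $H$, and join its terminals to the points of $L$ by a perfect matching. Let $H^+$ be the resulting graph, with the points as its terminals.

\begin{proposition}\label{prop:frame}
$H^+$ is an $(\ell+2)$-frame. If the largest height in $H$ is $\eta_0$, then the largest height in $H^+$ is $\eta_0+1$, and the diameter of $H^+$ is $2(\eta_0+1)+\ell+2$.
\end{proposition}
\begin{proof}
We begin with $2$-connectivity. If a point is deleted, then any two remaining points are still joined through the copy of their common line, and every copy is still attached to a point. Suppose that a vertex $v$ of $H_L$ is deleted. Any two points are joined by a path avoiding $H_L$, through a point off $L$ if necessary. Also, $H_L-v$ is connected and still attached to a point. In both cases the graph remains connected.

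Let $\widehat H_L$ be the geodetic graph formed by $H_L$, the points of $L$ and the matching between them. A path between two distinct points of the plane is cut by the points on it into segments. Each segment lies in one $\widehat H_L$ and has length at least $\ell+2$. So two distinct points are at distance $\ell+2$, and they are joined by a unique geodesic, which lies in the graph $\widehat H_L$ of their common line. A path that leaves $\widehat H_L$ and returns does so at two distinct points of $L$, and hence is not a geodesic. Thus any two vertices of $\widehat H_L$ are joined by a unique geodesic of $H^+$, and it lies in $\widehat H_L$.

For $x\in H_L$, let $t(x)\in L$ be the point matched to the terminal of $H_L$ nearest to $x$, and let $\eta(x)=d(x,t(x))$. For $a\in L\setminus\{t(x)\}$, the difference $d(x,a)-\eta(x)$ is an odd number between $1$ and $\ell$. Now let $b$ be a point off $L$. The first point on a path from $x$ to $b$ is some $a\in L$, and the shortest such path has length $d(x,a)+\ell+2$. The unique best choice is $a=t(x)$. So the geodesic from $x$ to $b$ is unique, and $d(x,b)-\eta(x)=\ell+2$ is odd. This verifies both conditions on the terminals, as well as the statement on heights.

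It remains to consider $x\in H_L$ and $y\in H_M$ with $L\ne M$. A geodesic between them has a first point $a\in L$ and a last point $b\in M$, and by the above it is determined by $(a,b)$. Its length is $\eta(x)+\eta(y)+c(a,b)$, where
\[
c(a,b)=\bigl(d(x,a)-\eta(x)\bigr)+d(a,b)+\bigl(d(y,b)-\eta(y)\bigr).
\]
We must show that $c$ has a unique minimizer on $L\times M$. If $t(x)=t(y)$, then $c$ vanishes at $(t(x),t(y))$ and nowhere else. Suppose that $t(x)\ne t(y)$. Among pairs with $a\ne b$, the least value of $c$ is $\ell+2$, attained only at $(t(x),t(y))$. There is at most one pair with $a=b$, since two lines meet at most once. For this pair $c\le\ell$ if $a\in\{t(x),t(y)\}$, and otherwise $c$ is a sum of two odd numbers. In neither case does it equal the odd number $\ell+2$. So $H^+$ is geodetic.

Finally, $d(x,y)\le\eta(x)+\eta(y)+\ell+2$ for all vertices $x,y$ of $H^+$. Equality holds when $x\in H_L$ and $y\in H_M$ for disjoint lines $L,M$. Such lines exist in an affine plane, and this gives the diameter.
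\end{proof}

\constrthm*
\begin{proof}
Let $G_0=K_q$, with every vertex a terminal. This is a $1$-frame of height $0$. Put $G_w=G_{w-1}^+$ for $w\ge 1$. By Proposition~\ref{prop:frame} and induction, $G_w$ is a $(2w+1)$-frame with $q^{2^w}$ terminals and largest height $w$, and its diameter is $2w+(2w+1)$.

In $G_1$ the terminals have degree $q+1$, and all other vertices have degree $q$. Each later step adds points of degree greater than $q$, raises the degrees of the old terminals, and leaves all other degrees unchanged. Hence $\delta(G_w)=q$.
\end{proof}

The graph $G_1$ is the flag graph of the affine plane from \cite{EL}. By Theorem~\ref{thm:main}, all the graphs $G_w$ with $w\ge 1$ are $q$-connected.

\section{Discussion}
Theorem~\ref{thm:main} determines the connectivity of every geodetic block. We close with some related questions that we could not settle.
\begin{enumerate}
\item Do any two branches in a geodetic block touch? We have proved this only for branches at one vertex or at the two ends of a thread. By Menger's theorem, a positive answer would give $\min\{\deg u,\deg v\}$ internally disjoint paths between any two nonadjacent vertices $u,v$.
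\item Can the bound in Theorem~\ref{thm:diam} be made linear in $R$? It cannot be lower than $(4R-1)/3$ in general. Indeed, replacing each edge of $K_4$ by a path of length $2w+1$ gives a geodetic block \cite{PS} with $R=3w+1$ and diameter $4w+1$.
\item The graphs $G_w$ with $w\ge 1$ contain triangles and are not regular. So they leave open the questions of Etgar and Linial \cite{EL} on geodetic blocks with $\delta(G)\ge 3$ and large girth, and on the number of cubic geodetic blocks. Their question about diameter exactly $3$ also remains open.
\end{enumerate}

\end{document}
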